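\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{example}[lemma]{Example}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dimtot}{\operatorname{dimtot}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\fil}{\operatorname{fil}}
\newcommand{\FT}{\operatorname{FT}}

\begin{document}

\title[Integrability of characteristic cycles]{Integrability of characteristic cycles in positive characteristic and a question of Drinfeld}
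\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety of dimension $n$. The singular support of a constructible \'etale sheaf on $X$ is a union of $n$-dimensional cones in $T^*X$, and the characteristic cycle assigns a multiplicity to each of them. In characteristic zero these cones are Lagrangian. In characteristic $p$ they need not be, and Drinfeld asked which cones occur. For surfaces, Deligne showed that all of them do.

We determine, in every dimension, both the cones and the multiplicities that occur. To a cone $C$ we attach a power $\iota(C)$ of $p$, which equals $1$ exactly when $C$ is Lagrangian. We prove that the possible multiplicities of $C$ are precisely the multiples of $\iota(C)$. In particular, every characteristic cycle is Lagrangian modulo $p$.

This has two applications:
\begin{itemize}
\item every irreducible $n$-dimensional cone is a component of a singular support, which answers Drinfeld's question;
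\item the singular support of a perverse sheaf on $\PP^n$ of complexity less than $p/4$ is a union of conormal varieties.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A constructible \'etale sheaf $\cF$ on a smooth $n$-dimensional variety $X$ has a singular support $SS(\cF)\subset T^*X$, constructed by Beilinson \cite{Bei}. Its irreducible components are closed conical subvarieties of dimension $n$. We call any such subvariety a \emph{cone}. Saito \cite{Sai} refined the singular support to the characteristic cycle
$$CC(\cF)=\sum_C m_C(\cF)[C],\qquad m_C(\cF)\in\Z .$$
The shape of this cycle depends on the characteristic.
\begin{itemize}
\item In characteristic zero the characteristic cycles are exactly the integral combinations of Lagrangian cones (see \cite{KS}). The Lagrangian property is the sheaf-theoretic form of the integrability theorem for $D$-modules (see \cite{Gab}).
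\item In characteristic $p>0$ wild ramification produces non-Lagrangian cones, as Deligne observed.
\end{itemize}

In \cite[1.3]{Bei} Drinfeld asks which cones are components of singular supports when $p>0$. It is reported there that Deligne realized every cone when $X$ is a surface. To our knowledge this has remained the best result on the question (compare \cite[\S2.2]{Zho}).

We show that all cones occur in all dimensions, and that the integrability theorem nevertheless survives as a condition on the multiplicities.

\subsection{The main results}$ $\\
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $C$ be a cone other than the zero section. The contact form of $\PP(T^*X)$ restricts to a rational $1$-form $\theta_C$ on the projectivization $\PP(C)$, defined up to a non-zero factor. We define the \emph{index} of $C$ by
$$\iota(C):=\gcd\{[E:k(\PP(C))] \mid E/k(\PP(C)) \text{ is finite and } \theta_C \text{ vanishes in } \Omega^1_{E/k}\}.$$
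The zero section has index $1$ by definition. The index is a power of $p$, and it equals $1$ if and only if $C$ is Lagrangian. If the symplectic form has generic rank $2\rho$ on $C$, then $p^\rho$ divides $\iota(C)$. The index can be larger than $p^\rho$ already for $n=3$.

\begin{mainthm}\label{Main}
Let $X$ be a smooth connected quasi-projective variety over $k$, and let $C_1,\dots,C_s\subset T^*X$ be distinct cones. As $\cF$ runs over the bounded constructible complexes on $X$, the vectors $(m_{C_1}(\cF),\dots,m_{C_s}(\cF))$ run exactly over
$$\iota(C_1)\Z\times\dots\times\iota(C_s)\Z .$$
In particular, every non-Lagrangian cone has multiplicity divisible by $p$ in every characteristic cycle.
\end{mainthm}

The theorem prescribes any finite set of multiplicities. Our sheaves may have further components, and we do not claim that every integral combination of the cycles $\iota(C)[C]$ is itself a characteristic cycle.

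The first application answers Drinfeld's question in the generality in which it was posed.

\begin{mainthm}\label{Drinfeld}
Let $X$ be a smooth connected variety over an arbitrary field of characteristic $p>0$. Every irreducible closed conical subset of $T^*X$ of dimension $\dim X$ is a component of the singular support of an irreducible perverse sheaf.
\end{mainthm}

The second says that for perverse sheaves that are small compared with $p$, the picture is the same as in characteristic zero.

\begin{mainthm}\label{Conormal}
Let $\cF$ be a perverse sheaf on $\PP^n_k$. Let $\chi_j$ be the Euler characteristic of its restriction to a general linear subspace of codimension $j$, with $\chi_{n+1}=0$. Suppose that
$$|\chi_j-2\chi_{j+1}+\chi_{j+2}|<p\qquad\text{for } 0\le j\le n-1 .$$
Then every component of $SS(\cF)$ is the conormal variety of its base.
\end{mainthm}

Sawin's complexity $c(\cF)$ (see \cite{SFFK}) is the largest sum of Betti numbers of these restrictions. So the hypothesis holds whenever $p>4c(\cF)$.

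\subsection{The Fourier transform and generating families}$ $\\
To prove divisibility we embed $X$ into a large vector space and study the Fourier transform of $\cF$ at infinity. Its behaviour under bounded shifts singles out a virtual Galois representation of dimension $m_C(\cF)$, whose ramification is governed by $\theta_C$. The dimension is computed by Laumon's stationary phase \cite{Lau}. On a Sylow subgroup, representations are sums of representations induced from characters, and for characters Kato's refined Swan conductor \cite{Kat} is given by an explicit formula. Our way of measuring ramification by shifts, and the computation for characters, follow Abbes and Saito \cite{AS}.

To construct sheaves we regard an extension $E$ as above as a Legendrian variety mapping inseparably onto $\PP(C)$. We then adapt the classical method of generating families from symplectic geometry. The term that handles inseparability is modelled on the map $(x,t)\mapsto(x^p+xt^2,t)$, which appears in the account of Deligne's result in \cite[1.3]{Bei}. As in \cite{Bei}, the Radon transform reduces the problem to cones lying over divisors.

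\subsection{Structure of the paper}$ $\\
Section \ref{prel} fixes notation and states the results that we quote.

Section \ref{cones} contains the geometry of cones: the index, test functions and the Legendre transform.

Sections \ref{div} and \ref{real} prove the two inclusions in Theorem \ref{Main}. They are independent of each other.

Section \ref{appl} deduces Theorems \ref{Drinfeld} and \ref{Conormal}.

\section{Notations and preliminaries}\label{prel}

\begin{itemize}
\item $k$ is algebraically closed of characteristic $p>0$, and $X$ is a smooth connected quasi-projective $k$-variety of dimension $n\ge1$, unless we say otherwise.
\item $\Lambda$ is a finite field of characteristic $\ell\ne p$. A \emph{sheaf} is an object of $D^b_c(X,\Lambda)$.
\item A \emph{cone} is an irreducible closed conical subvariety of $T^*X$ of dimension $n$. Its \emph{base} is its image in $X$. It is \emph{Lagrangian} if the symplectic form vanishes on its smooth locus.
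\item For a $k$-algebra $A$ we write $\Omega_A:=\Omega^1_{A/k}$.
\item $G_K$ is the absolute Galois group of a field $K$. Representations are continuous and finite dimensional over $\Lambda$.
\item When $\Lambda$ contains the $p$-th roots of unity, we fix a non-trivial character $\psi:\Z/p\to\Lambda^\times$. We write $\cL(g)$ for the Artin--Schreier sheaf of a function $g$.
\item $\Phi_x(\cF,f)$ is the stalk at $x$ of the vanishing cycles of $\cF$ with respect to a function $f$. The symbol $\dimtot$ denotes dimension plus Swan conductor, extended to complexes by alternating sums.
\item $x$ is a \emph{characteristic point} of $f$ if $df(x)\in SS(\cF)$.
\item Both $\PP(T^*\PP^n)$ and $\PP(T^*\PP^{n\vee})$ are identified with the incidence variety $Q\subset\PP^n\times\PP^{n\vee}$, and the two contact structures agree \cite[1.6.2]{Bei}. For a cone $C\subset T^*\PP^n$ other than the zero section, the \emph{Legendre transform} $C^\vee\subset T^*\PP^{n\vee}$ is defined by $\PP(C^\vee)=\PP(C)$.
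\end{itemize}

\subsection{Singular supports and characteristic cycles}

\begin{theorem}[{\cite[1.3, 1.4, 2.2]{Bei}}]\label{Beilinson}
Over any base field the following hold.
\begin{enumerate}
\item $SS(\cF)$ has pure dimension $n$. A function is universally locally acyclic relative to $\cF$ away from its characteristic points.
\item $SS(\cF)$ is the union of the singular supports of the irreducible perverse constituents of $\cF$. It commutes with extension of the base field.
\item Let $f:Y\to X$ be proper, with $Y$ smooth. If $(x,\xi)\in SS(Rf_*\Lambda)$, then $f^*\xi$ vanishes at some point of $f^{-1}(x)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[\S5, \S7]{Sai}}]\label{Saito}
The cycle $CC(\cF)$ has integer coefficients and is supported on $SS(\cF)$. It is additive in distinguished triangles and commutes with \'etale pullback, and $CC(\Lambda)=(-1)^n[T^*_XX]$. Moreover:
\begin{enumerate}
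\item (Milnor formula) If $x$ is an isolated characteristic point of $f$, then
$$-\dimtot\Phi_x(\cF,f)=(CC(\cF),df)_x .$$
\item If $\cF$ is perverse, then $m_C(\cF)>0$ for every component $C$ of $SS(\cF)$.
\item Let $L\subset X$ be a smooth subvariety of codimension $j$. Suppose that $SS(\cF)$ meets $T^*X|_L$ properly and contains no non-zero covector conormal to $L$. Then $CC(\cF|_L)$ is $(-1)^j$ times the push-forward of $CC(\cF)\cdot[T^*X|_L]$ to $T^*L$.
\item Let $\cF$ be a sheaf on $\PP^{n\vee}$ and let $\mathcal R\cF$ be its Radon transform on $\PP^n$. Then $m_C(\mathcal R\cF)=\pm m_{C^\vee}(\cF)$ for every cone $C$ other than the zero section.
\end{enumerate}
\end{theorem}

Each multiplicity can be computed from the Milnor formula with a function defined over $k$ (see Lemma \ref{test}(i)). Hence the multiplicities do not change when we enlarge $\Lambda$, or replace $k$ by a larger algebraically closed field.

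\subsection{Fourier transform and nearby cycles}$ $\\
Let $W$ be a finite dimensional $k$-vector space. Over any base, $\FT$ denotes the Fourier transform from $W^*$ to $W$, without cohomological shift. We write $\Psi$ for nearby cycles over a henselian trait. The next two lemmas are standard.

\begin{lemma}\label{commute}
$\FT$ commutes with $\Psi$.
\end{lemma}

\begin{proof}
$\FT$ is an equivalence over every base, and it commutes with pullback along morphisms of bases. So it also commutes with the right adjoints of these pullbacks. The functor $\Psi$ is a composition of functors of these two kinds.
\end{proof}

\begin{lemma}[Stationary phase]\label{phase}
Let $f$ be a function on $X$ with finitely many characteristic points. Consider $\cH:=\cF\otimes\cL(f/\tau)$ on the generic fiber of $X\times\Spec k[[\tau]]$. Then $\Psi\cH$ is supported on the characteristic points, and its stalk at such a point $x$ has Euler characteristic $(CC(\cF),df)_x$.
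\end{lemma}

\begin{proof}
Let $x$ be a closed point. Adding a constant to $f$ does not change $\cH$ on the geometric generic fiber, so assume $f(x)=0$. Let $f_{(x)}:X_{(x)}\to\A^1_{(0)}$ be the map of strict localizations, and put $\mathcal N:=Rf_{(x)*}\cF$. The formation of $\mathcal N$ commutes with arbitrary base change over $\A^1$ \cite[Th\'eor\`eme 2.1, Proposition 6.1]{Org}. Apply this to $\A^1\times\Spec k[[\tau]]\to\A^1$. By the projection formula,
$$(\Psi\cH)_x=\Psi\big(\mathcal N\otimes\cL(t/\tau)\big)_0,$$
where $t$ is the coordinate on $\A^1$.

There is a distinguished triangle $\cF_x\to\mathcal N\to j_!\Phi_x(\cF,f)$. Here $\cF_x$ is a constant complex and $j$ is the inclusion of the generic point of $\A^1_{(0)}$. The constant term contributes nothing, since $\Psi\cL(t/\tau)=0$ \cite[1.3.1.2]{Lau}. This proves the claim on the support.

For a representation $V$ of the inertia group at $0$, the complex $\Psi(j_!V\otimes\cL(t/\tau))_0$ is Laumon's local Fourier transform of $V$, placed in degree $1$. Its Euler characteristic is $-\dimtot V$ \cite[2.4.2, 2.4.3]{Lau}. Laumon uses $\ell$-adic coefficients. The equality for $\Lambda$ follows from Brauer's lifting theorem, because both sides are additive and compatible with reduction modulo $\ell$. It remains to apply the Milnor formula.
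\end{proof}

\subsection{Characters of local fields}\label{witt}$ $\\
A \emph{local field} will mean a field $L=E((\pi))$, with $E$ finitely generated over $k$. Its valuation is $v_L$. If $a\in L^\times$ has leading term $b\pi^j$, we put
$$\dlog a:=db/b+j\dlog\pi\ \in\ \Omega_E\oplus E\dlog\pi .$$

By Artin--Schreier--Witt theory, a character of $G_L$ of order dividing $p^s$ is represented by a Witt vector of length $s$,
$$a=\sum_{i=0}^{s-1}\mathsf V^{s-1-i}[a_i],\qquad a_i\in L .$$
Here $\mathsf V$ is the Verschiebung, and we use a character of $\Z/p^s$ extending $\psi$. For $r\ge0$ we write $a\in\fil_r$ if $p^iv_L(a_i)\ge-r$ for all $i$. For such $a$ put
$$\rho_r(a):=\sum_{a_i\neq0}\big(\pi^ra_i^{p^i}\bmod\pi\big)\dlog a_i .$$
We need the injectivity of the refined Swan conductor.

\begin{theorem}[{\cite[\S3]{Kat}, see also \cite{AS}}]\label{Kato}
Let $r\ge1$ and $a\in\fil_r$. If $\rho_r(a)=0$, then the character of $a$ is also represented by a Witt vector in $\fil_{r-1}$.
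\end{theorem}

\section{Cones in the cotangent bundle}\label{cones}

\subsection{The index}

\begin{definition}
Let $F$ be a finitely generated field over $k$ and let $\theta\in\Omega_F$. A finite extension $E/F$ \textbf{kills} $\theta$ if $\theta$ maps to zero in $\Omega_E$. The \textbf{index} $\iota(F,\theta)$ is the greatest common divisor of the degrees of all such extensions.
\end{definition}

Thus $\iota(C)=\iota(k(\PP(C)),\theta_C)$. In \'etale coordinates $x_i$ with dual coordinates $\xi_i$, such that $\xi_n\neq0$ generically on $C$, we may take $\theta_C=\sum_i(\xi_i/\xi_n)\,dx_i$. Clearly $\iota(C^\vee)=\iota(C)$.

\begin{lemma}\label{index}$ $\\
(i) If $\theta=\sum_{i=1}^ta_i\,db_i$, then $\iota(F,\theta)$ divides $p^t$. In particular the index is a power of $p$.\\
(ii) If $E/F$ is finite, then $\iota(F,\theta)$ divides $[E:F]\,\iota(E,\theta)$.\\
(iii) If $F'=F(t_1,\dots,t_m)$ is purely transcendental over $F$, then $\iota(F,\theta)$ divides $\iota(F',\theta)$.
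\end{lemma}

\begin{proof}
For (i), adjoin the $p$-th roots of the $b_i$. Part (ii) follows from the definition.

For (iii), let $E/F'$ kill $\theta$. Choose a smooth model $S$ of $F$ on which $\theta$ is regular. The field $E$ has a smooth model $Y$ that is finite and flat over an open subset of $S\times\A^m$. The pullback of $\theta$ to $Y$ is zero. For a general $a\in k^m$, the fiber of $Y$ over $\Spec F\times\{a\}$ is a finite $F$-scheme of degree $[E:F']$. Each of its residue fields maps to $S$ through $Y$, and so kills $\theta$. The number $[E:F']$ is an integral combination of the degrees of these fields.
\end{proof}

\begin{proposition}\label{rank}
Let $2\rho$ be the generic rank of the symplectic form on a cone $C$. Then $p^\rho$ divides $\iota(C)$. Moreover $\iota(C)=1$ if and only if $C$ is Lagrangian.
\end{proposition}

\begin{proof}
We may assume that $C$ is not the zero section. Write $k(C)=k(\PP(C))(t)$, so that the tautological form is $t\theta_C$ and the symplectic form is $\omega=d(t\theta_C)$. Let $E$ kill $\theta_C$, and let $p^a$ be its inseparable degree. Then $\Omega^1_{E(t)/k(C)}$ has dimension at most $a$. So the tangent map of $\Spec E(t)\to\Spec k(C)$ has rank at least $n-a$. Its image is isotropic for $\omega$, hence has dimension at most $n-\rho$. Therefore $a\ge\rho$.

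Conversely, $t\theta_C$ is the contraction of $\omega$ with the Euler vector field. So $\theta_C=0$ when $C$ is Lagrangian.
\end{proof}

\begin{example}
On a surface every non-Lagrangian cone has index $p$. In $T^*\A^3$, let $C$ be spanned by $\theta=dz-z\,dy$ over the plane $x=0$. Then $\rho=1$, but $\iota(C)=p^2$.

Indeed, $\iota(C)$ divides $p^2$ by Lemma \ref{index}(i). If it were smaller, an extension of inseparable degree $p$ would kill $\theta$. Then $\theta=h\,dg$ over a separable extension of $k(y,z)$. The derivation $\partial_y+z\partial_z$ would annihilate $g$, and so would its $p$-th power $z\partial_z$. This gives $dg=0$, a contradiction.
\end{example}

\subsection{Test functions}$ $\\
In this subsection $X$ is affine.

\begin{notation}\label{W}
Let $W\subset\cO(X)$ be the space of polynomials of degree at most $3$ in a fixed finite system of generators, and let $N:=\dim W$. For a cone $C$ put
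$$\Sigma_C:=\{(x,w)\in X\times W\mid dw(x)\in C\}.$$
\end{notation}

The space $W$ realizes all $2$-jets at one point, and all pairs of $1$-jets at two distinct points. The map $X\times W\to T^*X$ is a split surjection of vector bundles. So $\Sigma_C$ is integral of dimension $N$. If $C$ is not the zero section, the function field of $\PP(\Sigma_C)\subset X\times\PP(W)$ is purely transcendental over $k(\PP(C))$.

The following lemma is a variant of results in \cite[4.12, 4.13]{Bei}.

\begin{lemma}\label{test}$ $\\
(i) For every closed point $(x,\xi)\in C$ there is $w\in W$ such that $dw(x)=\xi$ and $(dw)^{-1}(C)$ is finite. Hence $\Sigma_C\to W$ is dominant and generically finite.\\
(ii) If $C$ is not Lagrangian, then $\Sigma_C\to W$ is generically \'etale.
\end{lemma}

\begin{proof}
(i) Let $W'=\{w\mid dw(x)=\xi\}$. The pairs $(y,w)\in(X-\{x\})\times W'$ with $dw(y)\in C$ form a variety of dimension at most $\dim W'$. So a general $w\in W'$ works.

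(ii) Choose a smooth point of $C$ at which the tangent space $T$ is not isotropic. It is enough to find $w$ such that the graph of $dw$ meets $C$ transversally at this point. In \'etale coordinates, $T\subset U\oplus U^*$ with $U=k^n$. The tangent space to the graph of $dw$ is the graph of the Hessian $H$. This can be any symmetric form on $U$ if $p$ is odd, and any alternating form if $p=2$.

Let $U_0$ be the projection of $T$ to $U$, and let $U_1\subset U$ be the annihilator of $T\cap U^*$. They have the same dimension. Define $\beta:U_0\times U_1\to k$ by $\beta(u,u')=\alpha(u')$, where $(u,\alpha)\in T$. The graph of $H$ is transversal to $T$ if and only if $H-\beta$ is non-degenerate on $U_0\times U_1$. If some $H$ is itself non-degenerate on $U_0\times U_1$, then a general multiple of it works.

Put $U_2=U_0\cap U_1$. Let $e_i$ and $f_i$ be bases of complements to $U_2$ in $U_0$ and in $U_1$. Take $H$ of maximal rank on $U_2$, let it pair $e_i$ with $f_i$, and let the remaining pairings be zero. This $H$ is non-degenerate on $U_0\times U_1$, unless $p=2$ and $\dim U_2$ is odd. In that situation let $e$ span the radical of $H|_{U_2}$.

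Case 1: $U_0\neq U_1$. Changing $H(e,e_1)$ and $H(e,f_1)$ to $1$ makes $H$ non-degenerate on $U_0\times U_1$.

Case 2: $U_0=U_1$. Since $T$ is not isotropic, $\beta$ is not symmetric, and hence not alternating. So we can choose $H$ such that $\beta(e,e)\ne0$. Then the coefficient of $t^{\dim U_0-1}$ in $\det(tH-\beta)$ is non-zero, and a general multiple of $H$ works.
\end{proof}

\begin{lemma}\label{Legendre}
Let $C_1,\dots,C_s$ be distinct cones, none of them the zero section. There are an open subset $X^\circ\subset X$ meeting all their bases and an \'etale map $g:X^\circ\to\PP^n$ with the following properties.\\
(i) The induced map $T^*X^\circ\to T^*\PP^n$ sends the $C_i$ birationally to distinct cones $C_i'$.\\
(ii) The base of each $(C_i')^\vee$ is a divisor.
\end{lemma}

\begin{proof}
Take a general $g=(w_1,\dots,w_n)\in W^n$, and let $X^\circ$ be the locus where $g:X\to\A^n$ is \'etale. This is a general linear projection of $X\subset W^*$, and the bases of the $C_i$ have dimension less than $n$. So $X^\circ$ meets each base, $g$ maps each base birationally to its image, and the images of distinct bases have distinct closures. This gives (i).

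By Lemma \ref{test}(i), the set $(dw_n)^{-1}(C_i)$ is finite and contains a point $x$ with $dw_n(x)\neq0$. Since $w_1,\dots,w_{n-1}$ are general, $x\in X^\circ$. Hence the fiber of $\PP(C_i|_{X^\circ})\to\PP^{n\vee}$ over the hyperplane $w_n=w_n(x)$ is finite and non-empty. So this map is generically finite, which gives (ii).
\end{proof}

\section{Divisibility of the multiplicities}\label{div}

In this section we prove the following theorem. We may enlarge $\Lambda$ freely.

\setcounter{lemma}{0}
\begin{theorem}[Integrability theorem]\label{Divisibility}
For every sheaf $\cF$ and every cone $C$, the index $\iota(C)$ divides $m_C(\cF)$.
\end{theorem}

\subsection{Representations of type $\theta$}$ $\\
Let $L$ be a local field with residue field $E$. Fix a non-zero element $\tau\in\m_L$.

For a finite separable extension $L_1/L$, consider the ring $R=\cO_{L_1}\langle u_1,\dots,u_d\rangle$, that is, the $\tau$-adic completion of $\cO_{L_1}[u]$. It is a regular noetherian domain. Its reduction $\bar R=R/\m_{L_1}R$ is a polynomial ring, and finite \'etale covers of $\Spec R$ correspond bijectively to those of $\Spec\bar R$. Thus every $g\in\bar R$ defines a local system $\cL(g)$ on $\Spec R$. We restrict it to $\Spec R[1/\tau]$.

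Distinct linear forms $g$ give non-isomorphic restrictions. Indeed, $R$ is normal, and a non-zero linear form is not of the form $h^p-h$ in $\bar R$.

\begin{definition}
A \textbf{shift} of $L$ is a $k$-algebra homomorphism $\varphi:\cO_L\to R$, with $R$ as above, such that $\varphi(a)\in a(1+\tau R)$ for all $a$.
\end{definition}

A shift is continuous and extends to $L\to R[1/\tau]$. The map $a\mapsto(\varphi(a)-a)/\tau$ induces a derivation $E\to\bar R$, and hence a linear map $\Omega_E\to\bar R$. We denote the latter by $\theta\mapsto\langle\theta,\varphi\rangle$.

\begin{definition}
Let $\theta\in\Omega_E$. A representation $V$ of $G_L$ has \textbf{type} $\theta$ if for every shift $\varphi$ we have, after enlarging $L_1$,
$$\varphi^*V\cong\cL(\langle\theta,\varphi\rangle)^{\oplus\dim V}\quad\text{on }\Spec R[1/\tau].$$
\end{definition}

This property passes to subrepresentations. It also passes to finite separable extensions $L'/L$, with the same $\tau$, because a shift of $L'$ restricts to a shift of $L$.

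\begin{proposition}\label{type}
If $V$ has type $\theta$, then $\iota(E,\theta)$ divides $v_L(\tau)\dim V$.
\end{proposition}

\begin{proof}$ $

Case 1: $V=\chi$ is a character of $p$-power order.

Write $L=E((\pi))$, and let $c\pi^e$ be the leading term of $\tau$. Choose a separating transcendence basis $y_1,\dots,y_d$ of $E/k$. For $r\ge1$, Hensel's lemma gives a continuous homomorphism $\varphi_r:\cO_L\to R=\cO_L\langle u_0,\dots,u_d\rangle$, congruent to the inclusion modulo $\pi^r$, with
$$\varphi_r(\pi)=\pi(1+\pi^ru_0),\qquad \varphi_r(y_i)=y_i+\pi^ru_i .$$
Identify $\Omega_E\oplus E\dlog\pi$ with the space of linear forms in $u$, by $\dlog\pi\mapsto u_0$ and $dy_i\mapsto u_i$. Then
$$\varphi_r(b)/b\equiv1+\pi^r\dlog b\pmod{\pi^{r+1}}\qquad\text{for } b\in L^\times.$$
So $\varphi_r$ is a shift for $r\ge e$. The element $\langle\theta,\varphi_r\rangle$ equals $c^{-1}\theta$ for $r=e$, and is zero for $r>e$.

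Suppose that $\chi$ is represented by $a\in\fil_r$, in the notation of subsection \ref{witt}. For $a_i\neq 0$ put $z_i=\varphi_r(a_i)/a_i-1\in\pi^rR$. Then
$$\varphi_r(a)-a=\sum_i\mathsf V^{s-1-i}\big([a_i]([1+z_i]-1)\big).$$
The components of the Witt vector $[1+z]-1$ are polynomials $c_l(z)\in\Z[z]$. Comparing ghost components gives $c_l(z)\equiv z \pmod{z^2}$. The relevant components of $[a_i]([1+z_i]-1)$ are $a_i^{p^l}c_l(z_i)$ for $0\le l\le i$. They lie in $\pi R$ for $l<i$. The last one lies in $R$ and is congruent to $a_i^{p^i}z_i$ modulo $\pi$.

So $\varphi_r(a)-a$ is a Witt vector over $R$ with reduction $\mathsf V^{s-1}[\rho_r(a)]$. Once $L_1$ is large enough to trivialize $\chi$, this gives
$$\varphi_r^*\chi\cong\cL(\rho_r(a)).$$

Take the least $r\ge e$ for which $\chi$ has a representative $a\in\fil_r$. Since $\chi$ has type $\theta$, we get $\rho_r(a)=\langle\theta,\varphi_r\rangle$. If $r>e$, then $\rho_r(a)=0$, and Theorem \ref{Kato} contradicts the choice of $r$. Hence $r=e$, and
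$$c^{-1}\theta=\rho_e(a)=\sum_{i:\ p^iv_L(a_i)=-e}b_i^{p^i}\Big(\frac{db_i}{b_i}-\frac{e}{p^i}\dlog\pi\Big),$$
where $b_i\in E^\times$ is the leading coefficient of $a_i$.

Let $p^t$ be the largest power of $p$ dividing $e$. Only indices $i\le t$ can occur in the sum, and only $i=t$ would contribute a non-zero multiple of $\dlog\pi$. As $\theta\in\Omega_E$, the index $t$ does not occur. So the sum has at most $t$ terms, and $\iota(E,\theta)$ divides $p^t$ by Lemma \ref{index}(i).

Case 2: the general case.

Let $\Gamma$ be the image of $G_L$ in $GL(V)$, and let $P\subset\Gamma$ be a Sylow $p$-subgroup. Since $\ell\neq p$, after enlarging $\Lambda$ we can write $V|_P=\bigoplus_i\operatorname{Ind}_{P_i}^P\chi_i$, with characters $\chi_i$. Let $L_i$ be the fixed field of $P_i$ and let $E_i$ be its residue field. The character $\chi_i$ is a subrepresentation of $V|_{G_{L_i}}$, so it has type $\theta$. By Case 1 and Lemma \ref{index}(ii), $\iota(E,\theta)$ divides
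$$[E_i:E]\,v_{L_i}(\tau)=[L_i:L]\,v_L(\tau)=[\Gamma:P]\,[P:P_i]\,v_L(\tau).$$
The index is a power of $p$, so it divides $[P:P_i]\,v_L(\tau)$. Now sum over $i$.
\end{proof}

\subsection{Proof of Theorem \ref{Divisibility}}$ $\\
We may assume that $X$ is affine and that $C$ is a non-Lagrangian component of $SS(\cF)$. Take $W$ as in Notation \ref{W}. Let $e_1,\dots,e_N$ be a basis of $W$ and let $w_1,\dots,w_N$ be the corresponding coordinates. We regard $X$ as a closed subvariety of $W^*$.

\begin{notation}$ $
\begin{itemize}
\item $F:=k(\PP(W))$ and $E:=k(\PP(\Sigma_C))$. By Lemma \ref{test}(ii), $E/F$ is finite and separable. Let $\bar E$ be an algebraic closure of $E$.
\item $\tau:=1/w_1$ and $K:=E((\tau))$. Thus $k(W)=F(\tau)\subset K$.
\item $w\in W(K)$ is the generic point of $W$, and $f:=\tau w=\sum_j f_je_j\in W\otimes F$.
\item $(x,[f])$, with $x\in X(E)$, is the generic point of $\PP(\Sigma_C)$. Put $x_j:=e_j(x)\in E$.
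\item $\theta:=\sum_jf_j\,dx_j\in\Omega_E$.
\item $V^i$ is the representation of $G_K$ on the $i$-th cohomology of $\FT(\cF)$ at $w$.
\end{itemize}
\end{notation}

The form $\theta$ is the pullback of the covector $df(x)$, so it is a non-zero multiple of the image of $\theta_C$. By Lemma \ref{index}(iii), $\iota(C)$ divides $\iota(E,\theta)$. Also $v_K(\tau)=1$. By Proposition \ref{type}, the theorem is therefore reduced to the following statement.

\begin{lemma}[Key Lemma]
There are subrepresentations $V^i_x\subset V^i$ such that\\
(i) $\sum_i(-1)^i\dim V_x^i=m_C(\cF)$;\\
(ii) $V^i_x\otimes\cL(-w(x))$ has type $-\theta$, where $w(x)=\sum_j w_jx_j\in K$.
\end{lemma}

\begin{proof}$ $

Step 1: nearby cycles.

Put $\cH:=\cF\otimes\cL(w)$ on $X_K$. The function $f$ on $X_{\bar E}$ has finitely many characteristic points $y$, by Lemma \ref{test}(i). Nearby cycles are unchanged by the extension of traits $E[[\tau]]\subset\bar E[[\tau]]$ \cite[3.7]{Del}. So Lemma \ref{phase}, applied over $\bar E$, shows that $\Psi\cH$ is a sum of complexes $M_y$ supported at these points.

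The covector $df(x)$ lies over the generic point of $\PP(C)$. Hence it belongs to no other component of $SS(\cF)$. By Lemma \ref{test}(ii), the graph of $df$ meets $C$ transversally there. Therefore
\begin{equation}\label{euler}
\textstyle\sum_i(-1)^i\dim H^i(M_x)=m_C(\cF).
\end{equation}

Let $\eta=(\eta_1,\dots,\eta_N)$ be coordinates on a second copy of $W$. The sheaf $\FT(\cH)$ is the pullback of $\FT(\cF)$ by the map $\eta\mapsto w+\eta$. By Lemma \ref{commute},
\begin{equation}\label{nearby}
\Psi\FT(\cH)=\bigoplus_yM_y\otimes\cL(\eta(y))\quad\text{on } W_{\bar E}.
\end{equation}

Step 2: the subrepresentations.

There is a unique continuous homomorphism $\sigma:\cO_K\to\cO_K\langle\eta\rangle$ that is congruent to the inclusion modulo $\tau$ and sends $w$ to $w+\eta$. On $F[[\tau]]$ it is given by
$$\tau\mapsto\frac{\tau}{1+\tau\eta_1},\qquad f_j\mapsto\frac{f_j+\tau\eta_j}{1+\tau\eta_1},$$
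and it extends to $E[[\tau]]$ by Hensel's lemma.

Put $\tilde K:=E(\eta)((\tau))\supset\cO_K\langle\eta\rangle$. The inclusion and $\sigma$ are two embeddings $K\to\tilde K$. Both have ramification index $1$ and residue extension $E(\eta)/E$. So in both cases $K$ is algebraically closed in $\tilde K$, and the induced map $G_{\tilde K}\to G_K$ is surjective.

Let $\Delta\subset G_{\tilde K}$ be the kernel of the map induced by the inclusion, and let $\Delta_0\subset\Delta$ be its inertia subgroup. Then $\Delta/\Delta_0=G_{\bar E(\eta)}$. The group $\Delta_0$ is pro-$p$, because it fixes all roots of $\tau$ of order prime to $p$.

The geometric generic stalk of the left side of \eqref{nearby} is the Galois cohomology of $\Delta_0$ with coefficients in $\sigma^*\FT(\cF)_w$. Taking $\Delta_0$-invariants is exact. Hence, as representations of $\Delta$,
$$(\sigma^*V^i)^{\Delta_0}\cong\bigoplus_yH^i(M_y)\otimes\cL(\eta(y)).$$
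The characters $\cL(\eta(y))$ are pairwise distinct. Let $V_x^i\subset\sigma^*V^i$ be the subspace on which $\Delta$ acts by $\cL(\eta(x))$. It has dimension $\dim H^i(M_x)$, so (i) follows from \eqref{euler}.

Since $x$ is defined over $E$, the character $\cL(\eta(x))$ is defined on all of $G_{\tilde K}$. As $\Delta$ is normal, $V_x^i$ is stable under $G_{\tilde K}$. Since $\sigma$ induces a surjection of Galois groups, $V_x^i$ is a $G_K$-subrepresentation of $V^i$.

Step 3: the shift $\sigma$.

The representation $\sigma^*V^i_x\otimes\cL(-\eta(x))$ is trivial on $\Delta$. So it becomes trivial over $\tilde KK_1$ for some finite separable extension $K_1/K$. Regard it as a local system on $\Spec R_1[1/\tau]$, where $R_1=\cO_{K_1}\langle\eta\rangle$.

The field $\tilde KK_1$ is the completed local field of $\Spec R_1$ at the generic point of the special fiber. So the local system is unramified there, and by Zariski--Nagata purity it extends to $\Spec R_1$. The extension is trivial at the generic point of the special fiber. Hence it is trivial on the special fiber, and hence on $\Spec R_1$. Thus
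\begin{equation}\label{universal}
\sigma^*V^i_x\cong\cL(\eta(x))^{\oplus\dim V^i_x}\quad\text{on }\Spec R_1[1/\tau].
\end{equation}

Step 4: arbitrary shifts.

Let $\varphi:\cO_K\to R$ be a shift. We may assume that $\cO_{K_1}\subset R$. The elements $\delta_j:=\varphi(w_j)-w_j$ lie in $R$, since $\tau w_j\in\cO_K$. Let $h:R_1\to R$ be the continuous $\cO_{K_1}$-algebra map with $h(\eta_j)=\delta_j$. The maps $h\sigma$ and $\varphi$ agree on $w$, and both are congruent to the inclusion modulo $\tau$. By continuity and Hensel's lemma they are equal.

By \eqref{universal}, $\varphi^*(V^i_x\otimes\cL(-w(x)))$ is therefore a sum of copies of the Artin--Schreier sheaf of the function
$$\sum_j\delta_jx_j-\varphi(w(x))=-w(x)-\sum_jf_j\frac{\varphi(x_j)-x_j}{\tau}-\sum_j\delta_j(\varphi(x_j)-x_j).$$
The first term on the right lies in $K$, so its sheaf becomes trivial after we enlarge the field of constants. The second term lies in $R$ and reduces to $\langle-\theta,\varphi\rangle$. The third lies in $\tau R$. This proves (ii).
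\end{proof}

\section{Realization of the multiplicities}\label{real}

\subsection{Reduction to cones over divisors}

\begin{proposition}[Key proposition]\label{Key}
Let $n\geq2$ and let $C$ be a cone whose base $D$ is a divisor. Let $E$ be an extension of $k(\PP(C))$ of degree $\delta$ that kills $\theta_C$. Let $D_1,\dots,D_m$ be prime divisors other than $D$. Then there is an integer $\kappa\ge0$ with the following property.

For every $e\ge3$ there are an open subset $X^\circ\subset X$ meeting $D,D_1,\dots,D_m$, a smooth variety $Y$, and a projective morphism $f:Y\to X^\circ$ such that
$$SS(Rf_*\Lambda)\subset C\cup T^*_XX\qquad\text{and}\qquad m_C(Rf_*\Lambda)=\pm e^\kappa\delta .$$
\end{proposition}

We first show that this proposition completes the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{Main}]
The vectors of multiplicities form a subgroup $\mathcal M\subset\Z^s$, since we can take direct sums and cohomological shifts. By Theorem \ref{Divisibility}, $\mathcal M\subset\prod_i\iota(C_i)\Z$.

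We prove the opposite inclusion. The multiplicity of the zero section can be adjusted by constant sheaves, so we may assume that no $C_i$ is the zero section. For $n=1$ skyscraper sheaves suffice, so let $n\ge2$. Sheaves can be extended by zero, so we may replace $X$ by an affine open subset meeting all the bases. By Lemma \ref{Legendre}, \'etale pullback and Theorem \ref{Saito}(4), we may then replace $X$ by $\PP^{n\vee}$ and $C_i$ by $(C_i')^\vee$. The indices do not change, and now all the bases are divisors.

Fix $i$, and fix an extension of degree $\delta$ that kills $\theta_{C_i}$. Apply the Key proposition to $C_i$ and to the bases that differ from the base of $C_i$, with $e=3$ and with $e=4$. We find that $\mathcal M$ contains the $i$-th basis vector multiplied by $3^\kappa\delta$ and by $4^\kappa\delta$. So it contains this vector multiplied by $\delta$. Varying the extension, we can replace $\delta$ by $\iota(C_i)$.
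\end{proof}

The rest of this section proves the Key proposition.

\subsection{A generating function}$ $\\
To \emph{shrink} $X$ will mean to replace it by an affine open subset meeting $D,D_1,\dots,D_m$. In this way we can remove any closed subset that contains none of these divisors. After shrinking, $X=\Spec A$ has \'etale coordinates $x_1,\dots,x_n$, and $C$ is generically spanned by
$$\xi=\sum_i\xi_i\,dx_i,\qquad \xi_i\in k(\PP(C)),\quad \xi_n=1 .$$
The field $k(\PP(C))=k(D)(\xi_1,\dots,\xi_{n-1})$ is finite over $k(D)$.

\begin{notation}$ $
\begin{itemize}
\item $E_1:=k(\PP(C))E^p$, and $u_1,\dots,u_\kappa$ is a $p$-basis of $E$ over $E_1$.
\item $v_1,\dots,v_r$, with $r\geq1$, generate $E_1$ over $k(D)$. We shrink $X$ so that all $u_j$ and $v_j$ are integral over $A$.
\item $B:=A[U_1,\dots,U_\kappa,V_1,\dots,V_r]$ and $B_1:=A[U_1^p,\dots,U_\kappa^p,V_1,\dots,V_r]$.
\item $I$ is the kernel of the map $B\to E$ given by $U_j\mapsto u_j$ and $V_j\mapsto v_j$. Put $I_1:=I\cap B_1$.
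\item $Z:=\Spec B/I$. It is finite over $D$ and has function field $E$.
\item $\cO:=B_I$, with maximal ideal $\m$. It is regular of dimension $\kappa+r+1$.
\item For $P\in B$, the ideal $J(P)$ is generated by $P$ and by all $\partial P/\partial U_j$ and $\partial P/\partial V_j$.
\end{itemize}
\end{notation}

\begin{lemma}\label{generating}
After adding one more generator $v_j$ if necessary, and shrinking $X$, there is $P\in I$ such that $dP=\xi$ in $\Omega_B\otimes E$ and $\cO/J(P)\cO$ has length $e^\kappa$.
\end{lemma}

\begin{proof}$ $

Step 1: the linear term.

After localizing $A$ at the generic point of $D$, the ring $B_1/I_1$ becomes $E_1$. The ring $B/I_1B$ becomes $E_1[U]/(U_j^p-u_j^p)_j=E$. So $I_1$ generates $\m$.

The differential identifies $\m/\m^2$ with the kernel of $\Omega_B\otimes E\to\Omega_E$. This kernel contains $\xi$, because $E$ kills $\theta_C$. It is spanned over $E$ by the $dg$ with $g\in I_1$. These differentials, and $\xi$ itself, have coordinates in $E_1$. So $\xi$ is an $E_1$-linear combination of them. After shrinking, the coefficients lift to $B_1$. We obtain $P_1\in I_1$ with $dP_1=\xi$.

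Step 2: the quadratic term.

Let $\mathcal T$ be the $E$-space with basis $\partial_{x_i},\partial_{U_j},\partial_{V_j}$. Let $\mathcal T_Z\subset\mathcal T$ be the annihilator of $\m/\m^2$; it is the space of $k$-derivations of $E$. Let $\mathcal V\subset\mathcal T$ be the span of the $\partial_{V_j}$, and put $\mathcal K:=\mathcal V\cap\mathcal T_Z$. Adding the generator $v_{r+1}=0$ increases $\dim\mathcal V/\mathcal K$ by one. So we may assume that this dimension is an even number $2q$.

Choose $g_1,\dots,g_{2q}\in I_1$ whose differentials give a basis of $(\mathcal V/\mathcal K)^*$. For $t\in k$ put
$$P_2:=P_1+t(g_1g_2+\dots+g_{2q-1}g_{2q})\in I_1 .$$
We still have $dP_2=\xi$, so $\partial_{V_j}P_2\in I$. The second partial derivatives of $P_2$ modulo $I$ define a symmetric bilinear form $H$ on $\mathcal T$, and $H(\mathcal V,\mathcal T_Z)=0$. Thus $H$ induces a form on $\mathcal V/\mathcal K$. We take $t$ general, so that this form is non-degenerate.

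We claim that $P_2,\partial_{V_1}P_2,\dots,\partial_{V_r}P_2$ are linearly independent in $\m/\m^2$. A linear relation has the form
$$H(\partial,\cdot)=c\,\xi,\qquad \partial=\textstyle\sum_j c_j\partial_{V_j},\quad c,c_j\in E .$$
Restricting it to $\mathcal V$ gives $\partial\in\mathcal K$. So $\partial$ is a derivation of $E$ that vanishes on $k(D)$, and $\partial(v_j)=c_j$. Evaluating the relation on $\partial_{x_i}$ gives $\partial(\xi_i)=c\,\xi_i$. Since $\xi_n=1$, we get $c=0$. So $\partial$ vanishes on all the $\xi_i$, and hence on $k(\PP(C))$. It also vanishes on $E^p$, and therefore on $E_1$. Thus all $c_j$ are zero, which proves the claim.

Step 3: the inseparable directions.

Choose $h_1,\dots,h_\kappa\in I_1$ that complete $P_2$ and the $\partial_{V_j}P_2$ to a regular system of parameters of $\cO$. Put
$$P:=P_2+\sum_{j=1}^\kappa U_jh_j^e .$$
The derivations $\partial_{U_j}$ vanish on $B_1$, so $\partial_{U_j}P=h_j^e$. Since $e\ge3$, we have $P\equiv P_2$ and $\partial_{V_j}P\equiv\partial_{V_j}P_2$ modulo $I^2$. So $dP=\xi$, and $P$, the $\partial_{V_j}P$ and the $h_j$ again form a regular system of parameters. Hence $\cO/J(P)\cO$ has length $e^\kappa$.
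\end{proof}

\subsection{Proof of the Key proposition}$ $

Step 1: a projective family.

Take $P$ from Lemma \ref{generating}. Then $Z$ is an irreducible component of the zero set of $J(P)$. Shrink $X$ so that $Z$ meets no other component. Choose $M\ge1$ such that $I^M\subset J(P)$ near $Z$.

Suppose that $P'\equiv P\pmod{I^{M+2}}$. Then $dP'=dP$ along $Z$. Near $Z$, the generators of $J(P')$ and of $J(P)$ are congruent modulo $I\cdot J(P)$. By Nakayama's lemma, $J(P')=J(P)$ near $Z$.

Below, degrees are taken in the variables $U,V$. The ring $B/I^{M+2}$ is finite over $A$. So for a large $d\ge\deg P$, the ideal $I^{M+2}$ has generators $G_\nu$ of degree at most $d$ which include, for each variable, a monic polynomial of degree $d$ in that variable alone. Their homogenizations of degree $d$ have no common zero in $X\times\PP^{\kappa+r}$ outside $Z$. Put
$$P':=P+\sum_\nu l_\nu G_\nu,$$
where the $l_\nu\in k[U,V]$ are general polynomials of degree at most $1$. Let $Y\subset X\times\PP^{\kappa+r}$ be defined by the homogenization of $P'$ of degree $d+1$, and let $f:Y\to X$ be the projection.

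Choose one closed point on each of $D,D_1,\dots,D_m$. Over such a point $x$, the products of the $G_\nu$ with linear forms define an immersion of $\PP^{\kappa+r}-Z_x$ into a projective space. By Bertini's theorem, $f$ is smooth at all points of $f^{-1}(x)-Z_x$.

Consider the closed subset of $Y$ on which the derivatives of its equation along $\PP^{\kappa+r}$ vanish. It is the disjoint union of $Z$ and a closed subset $Z'$. The set $f(Z')$ is closed and misses the chosen points, so we can remove it by shrinking $X$. Now $f$ is smooth outside $Z$. Along $Z$ we have $\partial P'/\partial x_n=1$, so $Y$ is smooth there as well.

At a point $y\in Z$ the conormal line to $Y$ is spanned by $dP'(y)$. This is a covector on $X$. It lies in $C$ for the generic point $y$ of $Z$, and hence for all $y$. By Theorem \ref{Beilinson}(3),
$$SS(Rf_*\Lambda)\subset C\cup T^*_XX .$$

Step 2: the multiplicity.

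Let $\tilde Z$ be the connected component of $\Spec B/J(P')$ supported on $Z$. It is a local complete intersection of dimension $n-1$, and its fundamental cycle is $e^\kappa[Z]$. Consider the map
$$\gamma:\tilde Z\times\mathbb G_m\to T^*X,\qquad(y,\lambda)\mapsto\lambda\sum_i\frac{\partial P'}{\partial x_i}(y)\,dx_i .$$
It is finite over the open set where the last cotangent coordinate is non-zero. On this set
$$\gamma_*[\tilde Z\times\mathbb G_m]=e^\kappa\delta\,[C].$$

By Lemma \ref{test}(i), there are a function $h$ and a closed point $x$ such that $dh(x)$ lies in the image of $\gamma$ and $(dh)^{-1}(C)$ is finite. The critical scheme of $h\circ f$ is cut out on $Y$ by the condition that $dh$ is a multiple of $dP'$. Near $f^{-1}(x)$ it is therefore isomorphic to the preimage under $\gamma$ of the graph of $dh$. In particular, the critical points $y\in f^{-1}(x)$ are isolated. Let $\mu_y$ be their Milnor numbers.

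The scheme $\tilde Z\times\mathbb G_m$ is Cohen--Macaulay, so these lengths are intersection multiplicities. By the projection formula,
$$\sum_y\mu_y=e^\kappa\delta\,(C,dh)_x .$$
By proper base change, $\Phi_x(Rf_*\Lambda,h)=\bigoplus_y\Phi_y(\Lambda,h\circ f)$. The Milnor formula, applied on $X$ and on $Y$, now gives
$$m_C(Rf_*\Lambda)\,(C,dh)_x=(-1)^{\dim Y}\sum_y\mu_y=(-1)^{\dim Y}e^\kappa\delta\,(C,dh)_x .$$
Since $(C,dh)_x>0$, the Key proposition follows. \qed

\section{Applications to singular supports}\label{appl}

\subsection{Drinfeld's question}

\begin{proof}[Proof of Theorem \ref{Drinfeld}]
Let $k_0$ be the base field, let $k$ be its algebraic closure, and let $C$ be the given subset. Choose an irreducible component $C'$ of $C_k$. Apply Theorem \ref{Main} on a connected affine open subset of $X_k$ that meets the base of $C'$, and extend by zero. We get a sheaf $\cF'$ on $X_k$ with $m_{C'}(\cF')\ne0$. In particular $C'\subset SS(\cF')$.

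The \'etale site is insensitive to purely inseparable extensions. So $\cF'$ comes from a sheaf on $X_{k_1}$ for some finite separable extension $k_1/k_0$. Let $\cF$ be the direct image of that sheaf to $X$. Then $\cF'$ is a direct summand of $\cF_k$. By Theorem \ref{Beilinson}(2), $C\subset SS(\cF)$, and $C$ lies in the singular support of some irreducible perverse constituent of $\cF$. It is a component of this singular support, since it has dimension $\dim X$.
\end{proof}

\subsection{Perverse sheaves of small complexity}

\begin{notation}
Let $\alpha$ and $\alpha^\vee$ be the pullbacks to $Q$ of the hyperplane classes of $\PP^n$ and $\PP^{n\vee}$. For a cone $C\subset T^*\PP^n$ and $0\le j\le n-1$ put
$$d_j(C):=[\PP(C)]\cdot\alpha^j\cdot(\alpha^\vee)^{n-1-j}\ \ge0 .$$
For the zero section these numbers are $0$.
\end{notation}

We need two lemmas. The first is the version for sheaves of the classical formula for the class of a projective variety.

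\begin{lemma}\label{class}
For every sheaf $\cF$ on $\PP^n$ and $0\le j\le n-1$,
$$\sum_Cm_C(\cF)\,d_j(C)=(-1)^j(\chi_j-2\chi_{j+1}+\chi_{j+2}).$$
\end{lemma}

\begin{proof}
The variety $Q$ is homogeneous of dimension $2n-1$, and $\PP(SS(\cF))$ has dimension at most $n-1$. By Kleiman's theorem on general translates, a general linear subspace satisfies the hypotheses of Theorem \ref{Saito}(3).

Case 1: $j=0$. Take a general pencil of hyperplanes, and blow up its axis to obtain a smooth map $g:\tilde\PP\to\PP^1$. No non-zero covector conormal to the axis lies in $SS(\cF)$. So $g$ is locally acyclic along the exceptional divisor, relative to the pullback of $\cF$. Away from the axis, the section $[dg]$ of $Q\to\PP^n$ is the preimage of a general line in $\PP^{n\vee}$. So the characteristic points are isolated, and $\sum_x(C,dg)_x=d_0(C)$. The Grothendieck--Ogg--Shafarevich formula and the Milnor formula give
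$$\chi_0+\chi_2=\chi(\tilde\PP,\cF)=2\chi_1-\sum_x\dimtot\Phi_x(\cF,g)=2\chi_1+\sum_Cm_C(\cF)\,d_0(C).$$

Case 2: the general case. Let $L$ be a general linear subspace of codimension $j$. The rational map $Q|_L\dashrightarrow\PP(T^*L)$ is defined on $\PP(SS(\cF))|_L$. It covers the linear projection $\PP^{n\vee}\dashrightarrow L^\vee$, so it preserves the class $\alpha^\vee$. Now apply Theorem \ref{Saito}(3), and Case 1 for $\cF|_L$.
\end{proof}

\begin{lemma}\label{degree}
Let $C\subset T^*\PP^n$ be a cone whose base $S$ has dimension $b<n$. Then $d_b(C)>0$. If $C$ is Lagrangian but is not the conormal variety of $S$, then $p$ divides $d_b(C)$.
\end{lemma}

\begin{proof}
The number $d_b(C)$ is the product of $\deg S$ and the degree of the generic fiber of $\PP(C)\to S$. So it is positive.

Let $C$ be Lagrangian, so that the tautological form vanishes on it. Suppose that $C\to S$ is generically smooth. Then a general covector in $C$ annihilates the tangent space of $S$, and by dimension $C$ is the conormal variety (this is the exercise in \cite[1.3]{Bei}). Otherwise $k(\PP(C))/k(S)$ is inseparable. Then every component of the geometric generic fiber has multiplicity divisible by $p$, and so $p$ divides the degree of this fiber.
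\end{proof}

\begin{proof}[Proof of Theorem \ref{Conormal}]
Suppose that a component $C$ of $SS(\cF)$ is not conormal, and let $b<n$ be the dimension of its base. If $C$ is not Lagrangian, then $p$ divides $m_C(\cF)$, by Theorem \ref{Divisibility} and Proposition \ref{rank}. If $C$ is Lagrangian, then $p$ divides $d_b(C)$, by Lemma \ref{degree}. Both numbers are positive, so $m_C(\cF)\,d_b(C)\ge p$.

Since $\cF$ is perverse, all the terms of the sum in Lemma \ref{class} are non-negative. Hence $|\chi_b-2\chi_{b+1}+\chi_{b+2}|\ge p$, contrary to the hypothesis.
\end{proof}

\end{document}
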